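# Quantitative developability of thin sheets: d-cones, the Kirchhoff limit, and finite element error estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex sheet of thickness $h$ with energy much smaller than $h^2|\log h|$ is approximately developable. This settles the Brandman–Kohn–Nguyen conjecture on conically constrained sheets and determines the energy scaling of a sheet pushed into a hollow cylinder. At energy $O(h^2)$ we construct a nearby exact isometry with no more bending energy. This gives convergence rates, without regularity assumptions, for the finite element approximation of bilayer plates and for the Kirchhoff limit of three-dimensional elasticity. The rates are powers of $1/|\log h|$, and no algebraic rate holds in general. A quadratic stabilization of the finite element energy restores an algebraic rate.

## 1. Introduction

Let $\mathbb O=\{F\in\mathbb R^{3\times2}:F^TF=I\}$ and $\iota(x)=(x,0)$. An *isometry* is a map $u$ with $\nabla u\in\mathbb O$ a.e., and $\mathrm{II}_u$ is its second fundamental form. Throughout, $\Omega\subset\mathbb R^2$ is a bounded convex domain, $h>0$ is small, and $L=|\log h|$. The plate energy is
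$$I_h(y)=\int_\Omega \operatorname{dist}^2(\nabla y,\mathbb O)+h^2|D^2y|^2 .$$

### Previous results

*Exact isometries.* Isometries of class $H^2$ are developable and can be approximated by smooth ones (Kirchheim [K], Pakzad [P], Hornung [H]). These results give no estimates for approximate isometries.

*Dimension reduction and numerics.* Friesecke, James and Müller [FJM1] derived Kirchhoff's bending theory from three-dimensional elasticity by Γ-convergence. Bartels and Palus [BP] proved Γ-convergence of a discretization of bilayer plates by discrete Kirchhoff triangles, assuming density of smooth isometries with the given boundary values. See [B, BBN, BNY, KM] for related methods. These proofs use compactness. To my knowledge, no rate was known for either limit.

*Cones.* For a disc with conical boundary values, the bound $I_h\gtrsim h^2L$ was proved with the centre pinned by Brandman, Kohn and Nguyen [BKN], and sharpened in [MO]. It was conjectured in [BKN] that pinning is unnecessary. Conti and Dondl [CD] recently proved this when the gradient is also prescribed on the boundary, and they list the case of prescribed position alone as open. They also record that, for a sheet pushed into a hollow cylinder, nothing beyond $h^{-2}\min I_h\to\infty$ was known (see [M, §5.1]).

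### Developability below the logarithmic threshold

**Theorem 1.** There are $\eta_0,C>0$, depending only on $\Omega$, with the following property. Let $y\in H^2(\Omega;\mathbb R^3)$ satisfy
$$\eta:=\frac{I_h(y)}{h^2L}+h^{1/20}\le\eta_0 .$$

(i) Every smooth, strictly convex $U\subset\Omega$ can be cut along finitely many disjoint chords into convex cells, on each of which $y$ is uniformly within $C\eta^{1/4}$ of an affine isometry.

(ii) For every open $D\subset\Omega$, the set $y(D)$ lies within distance $C\eta^{1/2}$ of the convex hull of $y(\partial D)$.

**Corollary 2.** Let $\Omega$ be the unit disc.

(a) Let $\Gamma\in C^1(\mathbb R/2\pi\mathbb Z;S^2)$ have unit speed and not be a great circle. If $y(e^{i\theta})=\Gamma(\theta)$ for all $\theta$, then $I_h(y)\ge c(\Gamma)h^2L$ for small $h$.

(b) Let $0<R<1$ and $\mathcal C=\{x_1^2+x_2^2<R^2,\ x_3<0\}$. Consider the maps $y$ that avoid the wall $\{x_1^2+x_2^2=R^2,\ x_3<0\}$ and satisfy $y(\partial\Omega)\cap\mathcal C=\emptyset$ and $y(0)=-de_3$. For $h^{1/50}\le d\le d_0(R)$, their infimal energy is $\asymp d^2h^2L$.

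For $\Gamma\in C^2$, the bound in (a) matches the standard upper bound [CD, Proposition 2.3].

### Exact isometries without loss of energy

Call $(y,F)\in H^1(\Omega;\mathbb R^3)\times H^1(\Omega;\mathbb R^{3\times2})$ *$\varepsilon$-almost isometric* if
$$\|\nabla y-F\|_2+\|\operatorname{dist}(\nabla y,\mathbb O)\|_2\le\varepsilon ,$$
and put $m=\|\nabla F\|_2$. Let $\|\cdot\|_*$ be the norm dual to the $C^2$ norm on $C_c^\infty(\Omega)$. Fix a positive definite quadratic form $Q$ on symmetric $2\times2$ matrices. For a triple $B=(B_1,B_2,B_3)$ of such matrices, put $Q(B)=\sum_kQ(B_k)$. Let $\Omega_0$ be empty or the intersection of $\Omega$ with an open half-plane.

**Theorem 3.** Let $(y,F)$ be $\varepsilon$-almost isometric, with $\varepsilon<1$ and $y=\iota$ on $\Omega_0$. Suppose that $m+\|B\|_2\le M$ and $\|B-D^2y\|_*\le\varepsilon$. For every $\sigma$ with $|\log\varepsilon|^{-1/900}\le\sigma\le\sigma_0$, there is an isometry $u\in C^\infty(\overline\Omega;\mathbb R^3)$ with $u=\iota$ on $\Omega_0$ and
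$$\|u-y\|_{H^1}\le C\sigma,\qquad \int_\Omega Q(\mathrm{II}_u)\le\int_\Omega Q(B),\qquad \|\nabla u\|_{C^2}\le C\sigma^{-74}.$$
The range extends to $\sigma\ge\varepsilon^{1/14400}$ if some $G\in H^1$ satisfies
$$\|\nabla F-G\|_2+\varepsilon^{1/4}\|\nabla G\|_2\le M\varepsilon^{1/8}.\tag{R}$$
The constants $\sigma_0$ and $C$ depend only on $\Omega,\Omega_0,Q,M$.

### Convergence rates

Let $\omega$ be a convex polygon and $\Gamma_D$ one of its sides. An $H^2$ isometry is *admissible* if $u=\iota$ and $\nabla u=\nabla\iota$ on $\Gamma_D$. Up to a constant, the bilayer energy is
$$E[u]=\int_\omega\tfrac12|D^2u|^2-\alpha\,\Delta u\cdot(\partial_1u\times\partial_2u)-f\cdot u .$$

On a quasi-uniform, shape-regular mesh of size $h$, the method of [BP] minimizes
$$E_h[y_h]=\int_\omega\tfrac12|\nabla F|^2-\alpha\,\widehat{\mathcal I}_h\big[\operatorname{div}F\cdot(\partial_1y_h\times\partial_2y_h)\big]-f\cdot y_h,\qquad F=\nabla_hy_h .$$
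Here $y_h$ is a discrete Kirchhoff function, $\nabla_h$ is the discrete gradient, and $\widehat{\mathcal I}_h$ is elementwise linear interpolation. The isometry constraint and the boundary conditions are imposed at the vertices. We integrate the load exactly. Define also
$$s_h(y_h)=\sum_T\|\nabla^2F\|_{L^2(T)}^2+h^{-1}\sum_e\|[\nabla F]\|_{L^2(e)}^2 .$$
The second sum runs over the interior edges and the edges in $\Gamma_D$, where the jump means the trace.

**Theorem 4.** Let $\gamma=1/1800$. The following hold with constants uniform for bounded $|\alpha|+\|f\|_2$.

(a) $|\min E_h-\min E|\le CL^{-\gamma}$. Every discrete minimizer is within $CL^{-\gamma}$ in $H^1$ of an admissible isometry $u$ with $E[u]\le\min E+CL^{-\gamma}$.

(b) For $\alpha=0$ and each small $h$, there is $f\in C_c^\infty(\omega;\mathbb R^3)$ with $\|f\|_2=1$ and $\min E-\min E_h\ge cL^{-5}$.

(c) Let $\alpha=0$ and $f=-e_3$. Replace the clamping by the obstacle condition $y_3\ge0$ on $\partial\omega$, imposed at the boundary vertices in the discrete problem. Then $\min E=0$ and the exact minimizers are flat, but every discrete minimizer satisfies
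$$-E_h[y_h]\ \asymp\ \max(-y_{h,3})\ \asymp\ \|\nabla\nabla_hy_h\|_2^2\ \asymp\ 1/L .$$

(d) For the stabilized energy $E_h+h^{1/4}s_h$, statement (a) holds with $h^{\gamma/16}$ in place of $L^{-\gamma}$.

Finally, let $W:\mathbb R^{3\times3}\to[0,\infty]$ be frame indifferent and $C^3$ near $I$, with $W(I)=0$ and $W\ge c\operatorname{dist}^2(\cdot,SO(3))$. Put
$$Q_3=D^2W(I),\qquad Q_2(A)=\min_{c\in\mathbb R^3}Q_3(A+c\otimes e_3),\qquad D_hY=(\partial_1Y\,|\,\partial_2Y\,|\,h^{-1}\partial_3Y).$$
For $Y$ equal to $\iota_h=(x_1,x_2,hx_3)$ on $\Gamma_D\times(-\frac12,\frac12)$, and for admissible $u$, define
$$J_h[Y]=\int_{\omega\times(-\frac12,\frac12)}h^{-2}W(D_hY)-f\cdot Y,\qquad J_0[u]=\int_\omega\tfrac1{24}Q_2(\mathrm{II}_u)-f\cdot u .$$

**Theorem 5.** For small $h$,
$$cL^{-5}\le\sup_{\|f\|_{L^2(\omega)}\le1}|\inf J_h-\min J_0|\le CL^{-\gamma}.$$

The orders in Corollary 2 and Theorem 4(c) are exact. The exponent $\gamma$ is very small and I do not claim it is optimal. Nonconvex domains and general clamped data are not treated.

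## 2. A mollification with small curvature

Place the origin in $\Omega$, and in $\Omega_0$ if that set is nonempty. A subscript $\delta$ denotes convolution with a radial mollifier supported in $B_\delta$.

The next lemma selects a mollification scale by averaging. This principle, and the covariance identity in the proof, are also the analytic core of [CD]. We prove the version we need.

**Lemma 6.** Let $(y,F)$ be $\varepsilon$-almost isometric, and let $\eta\ge m^2/|\log\varepsilon|+\varepsilon^{1/2}$ be small. There is $\delta\in[\varepsilon^{1/4},\varepsilon^{1/8}]$ such that
$$Z(x)=\lambda^{-1}y_\delta(\lambda x),\qquad \lambda=1-C_0\delta,$$
is smooth on $\overline\Omega$ and has the following properties. If $g=\nabla Z^T\nabla Z$ and $p_1,\dots,p_6$ are the entries of $\nabla Z$, then
$$\|g-I\|_\infty\lesssim\eta^{2/3},\qquad \sum_{k,l}\int_\Omega|\nabla p_k\wedge\nabla p_l|\lesssim\eta,\tag{1}$$
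$$\|D^2Z\|_2\lesssim1+m,\qquad \|\nabla Z-\nabla y\|_2+\|\nabla g\|_1\lesssim\delta(1+m^2).\tag{2}$$
If $y=\iota$ on $\Omega_0$, then $Z=\iota$ there. The constants do not depend on $m$.

If $m\le M$ and (R) holds, the same is true for $\eta\ge\varepsilon^{1/16}$, with constants depending on $M$.

*Proof.* Work on $\Omega^\delta=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\delta\}$. Choose $C_0$ so that $\lambda\overline\Omega\subset\Omega^\delta$ and $\lambda\Omega_0+B_\delta\subset\Omega_0$. Let $\|\cdot\|_x$ be the root mean square over $B(x,\delta)$, and put
$$o(x)=\min_{A\text{ constant}}\|\nabla y-A\|_x,\qquad e(x)=\min_{A\text{ affine}}\|\nabla y-A\|_x,$$
$$\beta(\delta)=\delta^{-2}\int_{\Omega^\delta}(e^2+o^3)+\sup_{\Omega^\delta}o^3 .$$
Poincaré's inequality gives $\|o\|_2\lesssim\delta m+\varepsilon$. Let $\tilde o_\delta,\tilde e_\delta,\tilde\beta$ be the same quantities with $F$ in place of $\nabla y$. Since $\|\nabla y-F\|_x\lesssim\varepsilon/\delta$, we have $\beta\lesssim\tilde\beta+\varepsilon$ for $\delta\ge\varepsilon^{1/4}$.

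*Step 1: there is $\delta$ with $\beta(\delta)\lesssim\eta$.* Project the values of $F$ onto the ball of radius 2. This does not increase $m$ and preserves $\|\nabla y-F\|_2\le\varepsilon$. Extend $F$ to a bounded field on $\mathbb R^2$, constant near infinity, with $\|\nabla F\|_{L^2(\mathbb R^2)}\lesssim m$.

We have $\tilde e_\delta(x)\lesssim\|F-F_\delta\|_x+\delta^2\|\nabla^2F_\delta\|_x$. The Fourier transform of the mollifier is $1+O(|\xi|^2)$ and decays rapidly. Plancherel's theorem therefore gives
$$\int_0^\infty\delta^{-2}\|\tilde e_\delta\|_2^2\,\frac{d\delta}\delta\lesssim m^2 .$$

The Sobolev–Poincaré inequality gives $\tilde o_\delta\lesssim\min(1,\delta\mathcal M)$, where $\mathcal M$ is the maximal function of $|\nabla F|$. Hence
$$\int_{\mathbb R^2}\int_0^\infty\delta^{-2}\tilde o_\delta^3\,\frac{d\delta}\delta\,dx\lesssim\int_{\mathbb R^2}\mathcal M^2\lesssim m^2 .$$
Also $\sup\tilde o_\delta^3\lesssim\delta^{-2}\int\tilde o_{2\delta}^3$. Thus $\int_0^\infty\tilde\beta\,d\delta/\delta\lesssim m^2$, and some $\delta\in[\varepsilon^{1/4},\varepsilon^{1/8}]$ has $\tilde\beta\lesssim m^2/|\log\varepsilon|$.

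Under (R), keep the original $F$ and take $\delta=\varepsilon^{1/4}$. Then $\tilde e_\delta\lesssim\delta\|\nabla F-G\|_x+\delta^2\|\nabla G\|_x$, and
$$\tilde o_\delta(x)\lesssim\|\nabla F\|_{L^2(B(x,\delta))}\lesssim\varepsilon^{1/8}+\delta^{3/4}\|G\|_8\lesssim\varepsilon^{1/16}.$$
Together with $\|o\|_2\lesssim\delta$, this gives $\beta\lesssim\varepsilon^{1/16}$.

*Step 2: the metric.* The dilation is harmless, so we estimate $y_\delta$ and use the same letters $g$ and $p_k$. Write $g=(\nabla y^T\nabla y)_\delta-K$. Since $\|\nabla y^T\nabla y-I\|_1\lesssim\varepsilon$, the first term is $I+O(\varepsilon\delta^{-2})$ in $L^\infty\cap W^{2,1}$, and its gradient is $O(\varepsilon/\delta)$ in $L^1$.

The commutator $K$ is unchanged when a constant is added to $\nabla y$. Putting the derivatives on the mollifier gives
$$|K|+\delta|\nabla K|\lesssim o^2,\qquad |D^2y_\delta|\lesssim o/\delta .$$
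These bounds yield the first part of (1) and the bounds on $D^2Z$ and $\nabla g$ in (2). The bound on $\nabla Z-\nabla y$ follows by comparing both with $F$. We also obtain
$$\int|\nabla g||D^2y_\delta|\lesssim\beta+\varepsilon\delta^{-2}\lesssim\eta .$$

*Step 3: the curvature.* Let $\operatorname{cc}g=\partial_{22}g_{11}-2\partial_{12}g_{12}+\partial_{11}g_{22}$. For smooth $v$,
$$\operatorname{cc}(\nabla v^T\nabla v)=-2\sum_k\det D^2v_k.\tag{3}$$
So for smooth $y$,
$$\operatorname{cc}K=-2\sum_k\big[(\det D^2y_k)_\delta-\det\big((D^2y_k)_\delta\big)\big].$$
This is a covariance of $D^2y$. It is therefore unchanged when a quadratic polynomial is subtracted from $y$. By density, $\operatorname{cc}K$ has the same invariance for $y\in H^1$.

The affine field $A$ realizing $e(x)$ satisfies $|\operatorname{curl}A|\lesssim e(x)/\delta$, as one sees by testing $\operatorname{curl}(A-\nabla y)$ with a bump function. Hence some quadratic $q$ has $\|\nabla y-\nabla q\|_x\lesssim e(x)$. It follows that $|\operatorname{cc}K|\lesssim e^2/\delta^2$, and so $\|\operatorname{cc}g\|_1\lesssim\eta$.

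Let $\nu$ and $\mathrm{II}$ be the unit normal and second fundamental form of $y_\delta$. Gauss' formula gives $D^2y_\delta=\nu\,\mathrm{II}+O(|\nabla g|)$. With (3), this yields
$$|\nabla p_k\wedge\nabla p_l|\lesssim|\det\mathrm{II}|+|\nabla g||D^2y_\delta|\lesssim|\operatorname{cc}g|+|\nabla g||D^2y_\delta| .$$
Integration completes the proof. ∎

## 3. Approximate rulings

The following lemma is a quantitative counterpart of Pogorelov's theorem that surfaces of zero extrinsic curvature are developable. The random grid is in the spirit of the Federer–Fleming deformation. The level curves in the proof need not be straight. We use only their endpoints, so no bound on the bending energy is needed.

Let $a_x(z)=Z(x)+\nabla Z(x)(z-x)$. Affine maps are measured in the norm of $C^1(\overline\Omega)$.

**Lemma 7.** Let $Z$ satisfy (1), let $U\subset\Omega$ be smooth and strictly convex, and let $C_1\eta^{1/2}\le\tau\le1$ with $C_1$ large. There are $n\lesssim\tau^{-1}\int_{\partial U}|D^2Z|$ disjoint closed chords $[z_j,z_j']$ of $U$, with $D^2Z\neq0$ at their endpoints, such that
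$$\sum_j\|a_{z_j}-a_{z_j'}\|\lesssim\eta/\tau.\tag{4}$$
Moreover, for each resulting closed cell $P$ and all $x,x'\in P\cap\partial U$,
$$|\nabla Z(x)-\nabla Z(x')|\lesssim\tau,\qquad |Z(x')-a_x(x')|\lesssim\tau\,d_{\partial U}(x,x')+\eta/\tau,\tag{5}$$
$$\|Z-a_x\|_{L^\infty(P)}\lesssim\tau^{1/2}.\tag{6}$$
Here $d_{\partial U}$ is the distance along $\partial U$.

*Proof.* Choose $t\in[0,\tau)^6$ uniformly at random, and put $\Lambda_k=\{x\in\overline U:p_k(x)\in t_k+\tau\mathbb Z\}$. By Sard's theorem, almost surely all these levels are regular for $p_k$ and for $p_k|_{\partial U}$. Then $\Lambda_k$ consists of finitely many disjoint loops and arcs, and the arcs end transversally on $\partial U$.

For $k\ne l$, the set $(p_k,p_l)(\overline U)$ has area $\lesssim\eta$ by (1). So $\Lambda_k$ meets $\Lambda_l$ with probability $\lesssim\eta/\tau^2$. The coarea formula gives
$$\mathbb E\int_{\Lambda_k}|\partial_sp_l|\,ds=\frac1\tau\int_U|\nabla p_k\wedge\nabla p_l|,\qquad \mathbb E\,\#(\Lambda_k\cap\partial U)\le\frac1\tau\int_{\partial U}|\nabla p_k| .$$
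By Markov's inequality we can fix $t$ so that:

- the sets $\Lambda_k$ are pairwise disjoint;
- the number $n$ of arcs obeys the stated bound;
- the total variation of $\nabla Z$ along all the arcs is $\lesssim\eta/\tau$.

Along any curve, $\partial_sa_x(z)=(\partial_s\nabla Z)(z-x)$. This proves (4) for the endpoints $z_j,z_j'$ of the arcs. The endpoints of disjoint arcs do not interlace on $\partial U$, so the chords are disjoint.

The boundary of a cell $P$ consists alternately of chords and pieces of $\partial U$. In the interior of each piece, $\nabla Z$ stays in one open cube of the grid. Two consecutive pieces abut the same level arc from the same side. The points just beside that arc, on that side, form a connected set that avoids every $\Lambda_k$. Hence the cube is the same for all the pieces, which is the first part of (5).

For the second part, follow $\partial P$ from $x$ to $x'$ along a path of length at most $d_{\partial U}(x,x')$. On a piece of $\partial U$, the function $Z-a_x$ changes by at most $C\tau$ times the length. Across chord $j$, it changes by at most $C\tau|z_j-z_j'|+\|a_{z_j}-a_{z_j'}\|$. Sum these bounds and use (4).

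Finally, write $z\in P$ as a convex combination $\sum\theta_ix_i$ with $x_i\in P\cap\partial U$, and put $a=a_x$. Then
$$|Z(z)-a(z)|^2=\sum_i\theta_i\big(|Z(z)-a(x_i)|^2-|a(z)-a(x_i)|^2\big).$$
By (1) and (5),
$$|Z(z)-a(x_i)|\le|z-x_i|+C\tau,\qquad |a(z)-a(x_i)|=|z-x_i|+O(\tau).$$
This proves (6). ∎

We also need the Alexandrov maximum principle. For every open $D\subset\Omega$ and every unit vector $e$,
$$\max_{\overline D}Z\cdot e\le\max_{\partial D}Z\cdot e+C\eta^{1/2}.\tag{7}$$
Indeed, suppose the two maxima differ by $d>0$. For $|q|<d/\operatorname{diam}\Omega$, the function $Z\cdot e-q\cdot x$ has an interior maximum. So the image of $\nabla(Z\cdot e)$ has area $\gtrsim d^2$. By (1), this area is $\lesssim\eta$.

**Proof of Theorem 1.** The pair $(y,\nabla y)$ is $h^{1/2}$-almost isometric and $m^2\le\eta L$. So Lemma 6 applies with $3\eta$ in place of $\eta$, and $\delta\le h^{1/16}$. Translate so that $y(0)=0$. The embedding $H^2\subset C^{0,1/2}$ gives
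$$\|Z-y\|_\infty\lesssim\delta^{1/2}(1+m)\lesssim h^{1/40}\le\eta^{1/2}.$$
Part (ii) now follows from (7). Part (i) follows from (6) with $\tau\asymp\eta^{1/2}$, since each $a_x$ is within $C\eta^{2/3}$ of an affine isometry. ∎

## 4. Cones

**Lemma 8.** Let $v_0\ge0$ be smooth and $2\pi$-periodic, with $\int(v_0^2-v_0'^2)>0$. For all small $a>0$ there is a 1-homogeneous isometry $u_a$, smooth away from $0$, such that
$$u_a\cdot e_3=a|x|v(\theta),\qquad 0.95\,v_0\le v\le1.05\,v_0,$$
$$|D^k(u_a-\iota)|\lesssim a|x|^{1-k}\quad(k=0,1,2).$$
If $v_0$ vanishes on a given arc, we can take $u_a=\iota$ on the corresponding sector.

*Proof.* Put $v=v_0(1+t\sin N\theta)$ for $0\le t\le\frac1{20}$. Fix $N$ so large that $\int(v^2-v'^2)<0$ at $t=\frac1{20}$. With $z=av$, the spherical curve $(\sqrt{1-z^2}\,e^{i\phi},z)$ has unit speed if
$$\phi'=\frac{\sqrt{1-z^2-z'^2}}{1-z^2}=1+\frac{a^2}2(v^2-v'^2)+O(a^4).$$
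By the intermediate value theorem, some $t$ gives $\int_0^{2\pi}\phi'=2\pi$, so the curve closes. Normalize $\phi(\theta_0)=\theta_0$ at one point, chosen in the arc if there is one. Let $u_a$ be the cone over this curve. ∎

Fix a smooth function $\chi_0$ equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. The map $\iota+\chi_0(|x|/h)(u_a-\iota)$ then has $I_h\lesssim a^2h^2L$.

**Proof of Corollary 2.** (a) If the claim fails, Theorem 1 applies along a sequence with $\eta\to0$. Take $U=\Omega$. The origin lies in some cell, and hence in the convex hull of three points of that cell on $\partial\Omega$.

Passing to the limit, we find $x_k=e^{i\theta_k}$, $k=1,2,3$, with $0\in\operatorname{conv}\{x_k\}$ and
$$|\Gamma(\theta_k)-\Gamma(\theta_l)|=|x_k-x_l| .$$
These points divide the circle into arcs of length at most $\pi$. On each arc, the length of $\Gamma$ equals the spherical distance between its endpoints. So $\Gamma$ is piecewise geodesic. Since it is $C^1$, it is a great circle, which is a contradiction.

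(b) The open set $D=y^{-1}(\mathcal C)$ contains $0$, and $y_3=0$ on $\partial D$. By Theorem 1(ii), either $\eta>\eta_0$ or $d^2\lesssim\eta$. Since $h^{1/20}\ll d^2$, the lower bound follows.

For the upper bound, take $v_0=2$ and $a=d/R$, and translate the smoothed cone by $-de_3$. Points with $|x|\ge R$ then have positive height. All other points have horizontal radius less than $R$. ∎

## 5. Proof of Theorem 3

Put $\rho=\sigma^2$ and $\tau=\rho^{150}$. In both ranges of $\sigma$, Lemma 6 provides $Z$ with $\eta\lesssim\tau^3$, and we also have $\varepsilon\le\delta\lesssim\tau^3$.

Averaging over dilates, choose a smooth, strictly convex $U$ with
$$(1-2\rho)\Omega\subset U\subset\Omega,\qquad \int_{\partial U}|D^2Z|\lesssim\rho^{-1}.$$
Put $V_k=(1-k\rho)U$. The boundaries of consecutive sets $V_k$ are at distance $\gtrsim\rho$ from each other. In particular, a chord that meets $V_1$ has length $\gtrsim\rho$.

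Lemma 7 gives $n\lesssim(\rho\tau)^{-1}$ chords. They avoid $\Omega_0$, because their endpoints lie outside the half-plane that defines it.

### Step 1. A folded approximation

Let $\ell_j$ be an affine function vanishing on chord $j$, with $|\nabla\ell_j|=1$ and $\ell_j(0)\le0$. Any two of the caps $U\cap\{\ell_j>0\}$ are nested or disjoint.

Give the index $j$, and the map $a_j=a_{z_j}$, to the cell immediately inside cap $j$. Give the index $0$ to the remaining cell, together with $a_0=a_z$ for one of its points $z\in\partial U$. Let $j^-$ be the index of the cell immediately outside cap $j$, and put $\Delta_j=a_j-a_{j^-}$. By (5) and (6), $\|\Delta_j\|\lesssim\tau$ and
$$Z=a_0+\sum_j\Delta_j\mathbf 1_{\{\ell_j>0\}}+O(\tau^{1/2})\quad\text{on }U .$$

Put $\mu_j=\nabla\Delta_j\nabla\ell_j\in\mathbb R^3$. The affine map $\Delta_j-\mu_j\ell_j$ is constant in the direction normal to chord $j$, and it equals $\Delta_j$ on that chord.

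Let $s_j$ be the length of the boundary arc of cap $j$. If $j^-\ne0$, each endpoint of chord $j$ is within boundary distance $s_{j^-}-s_j$ of an endpoint of chord $j^-$. By (4) and (5),
$$|\Delta_j|\lesssim\tau(s_{j^-}-s_j)+\eta/\tau$$
at both endpoints of chord $j$. If cap $j$ meets $V_1$, so does its chord, and therefore
$$\|\Delta_j-\mu_j\ell_j\|\lesssim\rho^{-1}\big(\tau(s_{j^-}-s_j)+\eta/\tau\big).$$

The caps containing a given point of $V_1$ form a chain, along which the first term telescopes. For the largest cap we use the bound $C\tau$. The total error is $\lesssim\tau/\rho^2$. So $Z_0=a_0+\sum_j\mu_j(\ell_j)_+$ satisfies
$$\|Z-Z_0\|_{L^\infty(V_1)}\lesssim\rho^{75},\qquad\sum_j|\mu_j|\lesssim\rho^{-1}.\tag{8}$$

Consequently, for symmetric matrix fields $\Phi\in C_c^\infty(V_1)$,
$$\Big|\int Q(B,\Phi)-\sum_j\mu_j\int_{\{\ell_j=0\}}Q(\nabla\ell_j\otimes\nabla\ell_j,\Phi)\,ds\Big|\lesssim\rho^{75}\|\Phi\|_{C^2}.\tag{9}$$
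Here $Q(\cdot,\cdot)$ is the bilinear form of $Q$, applied to each component of $B$.

### Step 2. Bundles of folds

Put $r=\rho^5$ and $b=\rho^{12}$. Divide $\partial U$ into arcs of length $\asymp r$, separated by gaps of length $\rho^9$. *Discard* the chords that have an endpoint in a gap. Averaging over shifts of the division, we can arrange that
$$\sum_{j\text{ discarded}}|\mu_j|\lesssim\rho^3.\tag{10}$$
Group the remaining chords into *bundles* according to the pair of arcs containing their endpoints. There are $\lesssim\rho^{-10}$ bundles. Call a bundle *active* if one of its chords meets $V_3$. All chords of an active bundle meet $V_1$.

For an active bundle $T$, choose coordinates in which a chord of $T$ meeting $V_3$ is $[0,l]\times\{0\}$. The chords of $T$ are ordered graphs of affine functions, of size $O(r)$ and slope $O(\rho^4)$. Let $q_-\le q_+$ be the two extreme ones. Every $x\in V_1$ with $|x_2|\le Cr$ has $x_1\in J=[c\rho,l-c\rho]$. Define
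$$d=q_+-q_-+2b,\qquad t=\frac{x_2-q_-(x_1)+b}{d(x_1)},\qquad S_T=\{x\in V_1:x_1\in J,\ 0\le t\le1\}.$$
The affine function $d$ is at least $2b$ on $[Cr,l-Cr]$. Hence
$$\max_Jd\lesssim\rho^{-1}\min_Jd.\tag{11}$$

*Claim: the strips $S_T$ are pairwise disjoint, and a chord meeting $S_T$ is either discarded or belongs to $T$.*

Suppose two disjoint chords pass within $b$ of a point $x\in V_1$. They do not cross in $B(x,c\rho)\subset U$, so their directions differ by $O(b/\rho)$. The gauge function of $U$ centred at $x$ is $C/\rho$-Lipschitz. So corresponding endpoints are at distance $O(b/\rho^2)\ll\rho^9$. If neither chord is discarded, they lie in the same bundle.

Let $K_T$ be the closed part of $\overline U$ between the extreme chords of $T$. A chord in $K_T$ that meets $V_1$ belongs to $T$. Any other chord that meets $S_T$ does so within distance $b$ of an extreme chord, and so it must be discarded.

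For distinct active bundles, neither of $K_T$ and $K_{T'}$ contains an extreme chord of the other, so these sets are disjoint. A point of $S_T\cap S_{T'}$ would then be within $b$ of an extreme chord of each bundle, which is impossible. This proves the claim.

### Step 3. Smoothing the folds by orthogonal projection

Choose $\phi\in C_c^\infty(0,1)$ with $0\le\phi\le1$, symmetric about $\frac12$, equal to 1 on $[b,1-b]$, and with $|\phi^{(k)}|\lesssim b^{-k}$. Let $\Psi''=\phi$, with $\Psi=0$ on $(-\infty,0]$.

Put $w_T=d\,\Psi(t)$ on $V_1\cap\{|x_2|\le Cr\}$. This function vanishes below the strip. Above the strip it equals the affine function $(\int\phi)\big(x_2-\frac12(q_++q_-)\big)$. Extend it to $V_1$ by these two expressions. Direct computation shows that $\nabla w_T$ is a function of $t$ alone, and that
$$D^2w_T=\frac{\phi(t)}d\,\xi\otimes\xi,\qquad \xi=d\,\nabla t=e_2+O(\rho^4).\tag{12}$$
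For $j\in T$, we have $(\ell_j)_+=w_T+\text{affine}+O(\rho^4)$ on $V_1$.

Choose $\chi\in C_c^\infty(V_1)$ with $0\le\chi\le1$, with $\chi=1$ on $V_2$, and with $|\nabla^k\chi|\lesssim\rho^{-k}$. Define
$$c_T=\frac{\int\chi\,Q(B,D^2w_T)}{\int\chi\,Q(D^2w_T)}\in\mathbb R^3,\qquad X=\text{affine}+\sum_{T\text{ active}}c_Tw_T ,$$
where the affine part is chosen below. The Hessians $D^2w_T$ have disjoint supports, so Bessel's inequality gives
$$\int_{V_2}Q(D^2X)\le\int_\Omega Q(B).\tag{13}$$

We now compare $c_T$ with $\sum_{j\in T}\mu_j$. Put
$$A_T=Q(e_2\otimes e_2)\int_J\frac{\chi(x_1,0)}{d(x_1)}\,dx_1 .$$
Since $\chi(\cdot,0)=1$ on an interval of length $\gtrsim\rho$, (11) gives $A_T\gtrsim\rho$ and $\max_Jd^{-1}\lesssim\rho^{-2}A_T$.

On the strip, $\chi(x)=\chi(x_1,0)+O(\rho^4)$ and $dx=d(x_1)\,dt\,dx_1$. On the chords of $T$, we have $\phi(t)=1$. So (12) shows that both
$$\int\chi\,Q(D^2w_T)\qquad\text{and}\qquad\int_{\{\ell_j=0\}}\chi\,Q(\nabla\ell_j\otimes\nabla\ell_j,D^2w_T)\,ds\quad(j\in T)$$
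equal $A_T(1+O(\rho^2))$. For a discarded chord, the second integral is at most $C\rho^{-2}A_T$ times the length of that chord in $S_T$. For all other chords it vanishes.

Apply (9) with $\Phi=\chi D^2w_T$, whose $C^2$ norm is $\lesssim b^{-5}=\rho^{-60}$. Sum over $T$, using (8), (10) and the disjointness of the strips:
$$\sum_T\Big|c_T-\sum_{j\in T}\mu_j\Big|\lesssim\rho^2\rho^{-1}+\rho^{-2}\rho^3+\rho^{-10}\rho^{75}\rho^{-60}\rho^{-1}\lesssim\rho .$$

For a chord in an inactive bundle, $(\ell_j)_+$ is affine on $V_3$. Hence a suitable affine part gives $\|X-Z\|_{L^\infty(V_3)}\lesssim\rho$. Both Hessians are bounded in $L^2(V_3)$, so interpolation gives
$$\|\nabla X-\nabla Z\|_{L^2(V_3)}\lesssim\rho^{1/2}=\sigma.\tag{14}$$
Also, $|c_T|\lesssim\rho^{-1}$, so $|D^2X|\lesssim\rho^{-13}$ and $|D^3X|\lesssim\rho^{-37}$.

### Step 4. An exact isometry

Fix $N\in C_c^\infty(\mathbb R^{3\times2};\mathbb R^3)$ with $|N|\le1$ and $N(F)=F_1\times F_2/|F_1\times F_2|$ near $\mathbb O$. Put
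$$\mathrm{II}=N(\nabla X)\cdot D^2X .$$

Near each point, at most one $w_T$ is not affine. So $\mathrm{II}$ is symmetric, and $\det\mathrm{II}=0$ by (12). Each row of $\mathrm{II}$ is locally a function of $t$ times $\nabla t$, and is therefore curl free.

These are the Gauss–Codazzi equations for the flat metric. Bonnet's theorem gives a smooth isometry $\tilde u$ on $V_3$ with $\mathrm{II}_{\tilde u}=\mathrm{II}$. Since $|N|\le1$, we have $Q(\mathrm{II})\le Q(D^2X)$. The bounds on $X$ give $\|\nabla\tilde u\|_{C^2}\lesssim\rho^{-37}=\sigma^{-74}$.

It remains to compare $\tilde u$ with $Z$. Let $R=(\nabla\tilde u\,|\,N(\nabla\tilde u))$ and $S=(\nabla Z\,|\,N(\nabla Z))$. For $\zeta\in\mathbb R^2\subset\mathbb R^3$, put $\Theta(\zeta)=e_3\otimes\zeta-\zeta\otimes e_3$. The frame equations are
$$\partial_jR=R\,\Theta(\mathrm{II}\,e_j),\qquad\partial_jS=S\,\Theta(\mathrm{II}_Ze_j)+O\big(|\nabla g|+|g-I||D^2Z|\big).$$

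Put $\zeta=\nabla(Z-X)^TN(\nabla X)$. By (14), $\|\zeta\|_2\lesssim\sigma$ and $\|\nabla\zeta-(\mathrm{II}_Z-\mathrm{II})\|_1\lesssim\sigma$. The frame equations, with (1) and (2), now give
$$\big\|\nabla\big[S(I-\Theta(\zeta))R^T\big]\big\|_{L^1(V_3)}\lesssim\sigma .$$
By the Sobolev–Poincaré inequality, $SR^T$ is within $C\sigma$ in $L^2$ of a constant matrix. By (1), this matrix can be taken in $SO(3)$. After a rotation of $\tilde u$, we therefore have $\|\nabla\tilde u-\nabla Z\|_{L^2(V_3)}\lesssim\sigma$.

Set $u(x)=\tilde u((1-6\rho)x)/(1-6\rho)$ on $\overline\Omega$. Bending energy is scale invariant, so (13) gives the energy inequality. By (2), $\|\nabla u-\nabla y\|_2\lesssim\sigma$, and a translation gives the $H^1$ bound.

Finally, the strips lie within $Cr$ of chords, so they avoid $(1-6\rho)\Omega_0$. Hence $u$ is affine on $\Omega_0$, and within $C\sigma$ of $\iota$ there. A rigid motion of size $O(\sigma)$ makes $u=\iota$ on $\Omega_0$. ∎

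## 6. Proof of Theorem 4

We use the following standard properties of the element [BP, §3].

- The degrees of freedom are the values and gradients at the vertices. On an edge, $y_h$ and $F=\nabla_hy_h$ depend only on the degrees of freedom at its endpoints.
- The field $F$ is continuous and piecewise quadratic, and it equals $\nabla y_h$ at the vertices.
- On each triangle, $\|F-\nabla y_h\|_{L^2(T)}\lesssim h\|\nabla F\|_{L^2(T)}$.
- Interpolation reproduces quadratic polynomials and their gradients.

Since $F\in\mathbb O$ at the vertices, scaling shows that $(y_h,F)$ is $Chm$-almost isometric and that $y_h$ is $C(1+m)$-Lipschitz.

Put $\mathcal T(F)=\int_\omega N(F)\cdot\operatorname{div}F$. The integral multiplying $\alpha$ in $E_h$ is $O(m)$. It differs from $\mathcal T(F)$ by $O(hm^2)$: on each triangle, freeze $N(F)$ at a vertex and use that $\operatorname{div}F$ is affine.

For $F,F'$ in a bounded subset of $H^1$,
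$$|\mathcal T(F)-\mathcal T(F')|\lesssim\|F-F'\|_2^{1/2}.\tag{15}$$
To see this, integrate $\int N(F')\cdot\operatorname{div}(F-F')$ by parts and use $\|v\|_{L^2(\partial\omega)}^2\lesssim\|v\|_2\|v\|_{H^1}$.

**Parts (a) and (d).** Attach a thin triangle $\Omega_0$ to $\omega$ along $\Gamma_D$ so that the resulting domain $\Omega$ is convex. Extend all deformations by $\iota$, and extend $F$ by $\nabla\iota$.

Let $y_h$ be a discrete minimizer. Comparison with $\iota$ gives $m\lesssim1$. Apply Theorem 3 with $\varepsilon=Ch$, $Q=|\cdot|^2$ and $B=\operatorname{sym}\nabla F$. Using (15) and $|D^2u|=|\mathrm{II}_u|$, we obtain an admissible $u$ with
$$\|u-y_h\|_{H^1}\lesssim\sigma,\qquad E[u]\le E_h[y_h]+C\sigma^{1/2}.\tag{16}$$
In case (a) we take $\sigma\asymp L^{-1/900}$.

In case (d), comparison with $\iota$ also gives $s_h(y_h)\lesssim h^{-1/4}$. Let $G$ be the continuous, piecewise affine nodal average of $\nabla F$, set to zero on $\Gamma_D$ and on $\Omega_0$. The averaging estimate of [KP] gives
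$$h^{-1}\|\nabla F-G\|_2+\|\nabla G\|_2\lesssim s_h(y_h)^{1/2}\lesssim h^{-1/8}.$$
So (R) holds, and we can take $\sigma\asymp h^{1/14400}$ in (16).

For the opposite inequality, let $u_*$ minimize $E$. Theorem 3 applies to $(u_*,\nabla u_*)$ with $B=D^2u_*$ and arbitrarily small $\varepsilon$. With $\sigma=h^{1/1000}$ it gives a smooth admissible $u$ with
$$E[u]\le\min E+Ch^{1/2000},\qquad \kappa:=\|\nabla u\|_{C^2}\lesssim h^{-0.074}.$$
Its interpolant $u_h$ satisfies the discrete constraints. Since quadratics are reproduced,
$$\|u_h-u\|_\infty+\|\nabla_hu_h-\nabla u\|_{W^{1,\infty}}\lesssim h\kappa .$$
Also $s_h(u_h)\lesssim\kappa^2$, where we use $D^2u=0$ on $\Gamma_D$. Therefore
$$E_h[u_h]+h^{1/4}s_h(u_h)\le\min E+Ch^{1/2000}.$$
Together with (16), this proves (a) and (d).

**Discrete cones.** Now place the origin in $\omega$. Let $u_{a,h}$ interpolate the cone $u_a$ of Lemma 8, with gradient $\nabla\iota$ at the tip if the tip is a vertex. It satisfies the nodal isometry constraint exactly. Scaling on each triangle gives
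$$|u_{a,h}-u_a|\lesssim ah,\qquad|\nabla\nabla_hu_{a,h}|\lesssim\frac a{h+|x|},\qquad\|\nabla\nabla_hu_{a,h}\|_2^2\lesssim a^2L.\tag{17}$$

**Part (b).** Let $f=\ell^{-1}\psi(|x|/\ell)e_3$, where $\psi\in C_c^\infty(0,1)$ satisfies $\int\psi r\,dr=0$ and $\int\psi r^2dr>0$. Normalize $\psi$ so that $\|f\|_2=1$. Then $f$ annihilates affine maps, and $\|f\|_1\lesssim\ell$.

We first bound $\min E$ from below. By [K, P], an $H^2$ isometry $u$ is $C^1$ in $\omega$. Moreover, each point either has a neighbourhood on which $\nabla u$ is constant, or lies on a chord on which $\nabla u$ is constant.

Suppose $x,x'\in B_\ell$ and $\nabla u(x)\ne\nabla u(x')$. Moving the two points along $[x,x']$ to points with the same respective gradients, we may assume that both lie on such chords. These chords do not cross in $\omega$, so they stay within $C\ell$ of each other along a fixed length. Integrating across the region between them gives
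$$|\nabla u(x)-\nabla u(x')|\lesssim\ell^{1/2}\|D^2u\|_2 .$$
Hence $|\int f\cdot u|\lesssim\ell^{5/2}\|D^2u\|_2$, and
$$\min E\ge-C\ell^5.\tag{18}$$

The side $\Gamma_D$ subtends an angle less than $\pi$ at the origin. The complementary interval of angles is longer than $\pi$, so its first Dirichlet eigenvalue is less than 1. It therefore supports a function $v_0$ as in Lemma 8.

The resulting $u_{a,h}$ satisfies the boundary conditions. For $\ell\gg h$, (17) gives $E_h[u_{a,h}]\le Ca^2L-ca\ell^2$. Optimizing in $a$ yields $\min E_h\le-c\ell^4/L$. Take $\ell=c_0/L$ with $c_0$ small and compare with (18).

**Part (c).** Here $\Omega=\omega$. Theorem 1(ii), with $h\to0$, shows that every $H^2$ isometry with $u_3\ge0$ on $\partial\omega$ has $u_3\ge0$ in $\omega$. So $\min E=0$, and it is attained only by flat placements at height zero.

Mollify the gauge function of $\omega$ in the angular variable and rescale it, to obtain $v_0>0$ with $1.1\le|x|v_0\le1.2$ on $\partial\omega$. Convexity gives $v_0+v_0''\ge0$. Hence $\int(v_0^2-v_0'^2)=\int v_0(v_0+v_0'')>0$, and Lemma 8 applies.

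We have $|x|v\ge1$ on $\partial\omega$. The gauge function has mean $2/3$ over $\omega$, so the mean of $|x|v$ is at most $0.84$. Thus $u_{a,h}-ae_3$ satisfies the constraints and has energy at most $Ca^2L-ca$. This gives $\min E_h\le-c/L$.

Let $y_h$ be a minimizer and put $s=\max(-y_{h,3})$. The Lipschitz bound gives $m^2\lesssim s\lesssim1+m$, so $m\lesssim1$. It then also gives $y_{h,3}\ge-Ch$ on $\partial\omega$.

Apply Lemma 6 with $\varepsilon=Ch$. Up to a translation, $\|Z-y_h\|_\infty\lesssim h^{1/8}$, so (7) gives $s\lesssim mL^{-1/2}+h^{1/8}$. Since $\frac12m^2-|\omega|s\le E_h[y_h]\le-c/L$, we obtain
$$m^2+L^{-1}\lesssim s\lesssim mL^{-1/2}+h^{1/8}.$$
As $h^{1/8}\ll1/L$, this forces $m^2\asymp s\asymp-E_h[y_h]\asymp1/L$. ∎

## 7. Proof of Theorem 5

The forms $Q_3$ and $Q_2$ depend only on symmetric parts, and they are positive definite on symmetric matrices. We use $\Omega$ and $\Omega_0$ as in the proof of Theorem 4(a).

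**Lower bound for $\inf J_h$.** Let $J_h[Y]\le J_h[\iota_h]$, and extend $Y$ by $\iota_h$. Poincaré's inequality gives $\int W(D_hY)\lesssim h^2$. By [FJM2, Theorem 6], there are $R:\Omega\to SO(3)$ and $\tilde R=(F\,|\,n):\Omega\to\mathbb R^{3\times3}$ with
$$\|D_hY-R\|_2+\|R-\tilde R\|_2\lesssim h,\qquad\|\tilde R\|_\infty+\|\nabla\tilde R\|_2\lesssim1 .$$
With $y=\int Y\,dx_3$, the pair $(y,F)$ is $Ch$-almost isometric.

Following [FJM1], put $G=(R^TD_hY-I)/h$ and $G'=G\mathbf 1_{\{|G|\le h^{-1/2}\}}$. Then $\|G\|_2\lesssim1$ and $\|G-G'\|_1\lesssim h^{1/2}$. Define $A_{ij}=-12\int x_3G'_{ij}\,dx_3$ for $i,j\le2$. Taylor expansion, followed by projection onto multiples of $x_3$, gives
$$h^{-2}\int W(D_hY)\ge\frac12\int Q_3(G')-Ch^{1/2}\ge\frac1{24}\int_\Omega Q_2(A)-Ch^{1/2}.\tag{19}$$

We claim that $B=Re_3\operatorname{sym}A$ satisfies $\|B-D^2y\|_*\lesssim h^{1/2}$. Write $\approx$ for equality up to such an error. Terms of size $h^{1/2}$ in $L^1$ are $\approx0$. By integration by parts, so is any term $a\,\partial b$ with $\|a\|_{H^1}\lesssim1$ and $\|b\|_2\lesssim h$.

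The field
$$\xi=\frac{12}h\int x_3Y\,dx_3=\int6\big(\tfrac14-x_3^2\big)h^{-1}\partial_3Y\,dx_3$$
satisfies $\|\xi-n\|_2\lesssim h$ and $\partial_j\xi=12\int x_3RGe_j\,dx_3$. Therefore
$$Re_3A_{ij}\approx-n(F_i\cdot\partial_j\xi)\approx-n(F_i\cdot\partial_jn)\approx n(n\cdot\partial_jF_i)\approx\partial_jF_i-\sum_kF_k(F_k\cdot\partial_jF_i).$$

Put $H=F^TF-I$, so that $\|H\|_2\lesssim h$. The expression $2F_k\cdot\partial_jF_i$ equals $\partial_jH_{ik}+\partial_iH_{jk}-\partial_kH_{ij}$ plus terms of the form $\pm F_l\cdot\operatorname{curl}(F-\nabla y)$. So the last sum is $\approx0$. Since $\partial_jF_i\approx\partial_{ij}y$, the claim follows.

Apply Theorem 3 with $Q=Q_2$ and $\varepsilon=Ch^{1/2}$. By (19), it gives an admissible $u$ with $J_0[u]\le J_h[Y]+CL^{-1/900}$.

**Upper bound for $\inf J_h$.** Apply Theorem 3 with $Q=Q_2$ and $\sigma=h^{1/1000}$ to a minimizer of $J_0$. We obtain a smooth admissible $u$ with $J_0[u]\le\min J_0+C\sigma$ and $\kappa=\|\nabla u\|_{C^2}\lesssim h^{-0.074}$.

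Let $R=(\nabla u\,|\,\nu)$ be its frame. Let $c$ be the vector, linear in $\mathrm{II}_u$, for which $Q_3(-\mathrm{II}_u+c\otimes e_3)=Q_2(\mathrm{II}_u)$. The map $Y=u+hx_3\nu+\frac12h^2x_3^2Rc$ satisfies the boundary condition, and
$$R^TD_hY=I+hx_3(-\mathrm{II}_u+c\otimes e_3)+O(h^2\kappa^2).$$
Taylor expansion gives $J_h[Y]\le J_0[u]+Ch\kappa^4\le\min J_0+Ch^{1/1000}$.

**No algebraic rate.** Take the load and the cone from the proof of Theorem 4(b). As in (18), $\min J_0\ge-C\ell^5$. Let $\nu_a$ be the normal of $u_a$, and put
$$Y=\iota_h+\chi_0(|x|/h)\,(u_a+hx_3\nu_a-\iota_h),\qquad x=(x_1,x_2).$$
Then $\operatorname{dist}(D_hY,SO(3))\lesssim ah/(h+|x|)$, so $J_h[Y]\le Ca^2L-ca\ell^2$. The same choices of $a$ and $\ell$ give $\min J_0-\inf J_h\ge cL^{-5}$. ∎
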